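# Existence of minimal Lagrangians in negative Kähler–Einstein surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every embedded monotone Lagrangian in a closed negative Kähler–Einstein surface is homologous to a nonempty union of branched minimal Lagrangians of no greater total genus. No smallness or symmetry assumption is needed. For π₁-injective Lagrangians in nonpositively curved surfaces we obtain a canonical smooth minimal Lagrangian immersion. As an application, we prove the Legendrian form of the nearby Lagrangian conjecture for closed oriented surfaces of genus at least two.

## 1. Introduction

Let $(M,I,g,\omega)$ be a closed Kähler surface, with $\omega=g(I\cdot,\cdot)$. We call it *negative Kähler–Einstein* (KE) if $\mathrm{Ric}=-g$. Real surfaces are closed, connected and oriented unless stated otherwise. A *branched minimal Lagrangian* is a nonconstant weakly conformal harmonic map $v:\Sigma\to M$ with $v^*\omega=0$.

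### Previous results

Lotay and Pacini [LP1] proved that minimal Lagrangians in negative KE manifolds are isolated and persist under small KE deformations. In [LP2] they pose the global existence and uniqueness problem, which is also the negative KE case of the Thomas–Yau–Joyce programme [J, §4.2]. To my knowledge, the best results so far are the following.

- Lee [L2] showed that in complex dimension two, a class represented by branched minimal Lagrangians stays so represented throughout a connected component of the KE moduli space. This needs a minimal Lagrangian to start from.
- Examples come from real structures, from products of curves [S, L1, LMN], from gluing near degenerations [BR], and from the mean curvature flow of almost minimal Lagrangians [Li].
- Schoen and Wolfson [SW] minimize area among Lagrangian surfaces. Their minimizers can have cone points and need not be minimal surfaces.
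- Imagi [Im] proved uniqueness theorems under Floer-theoretic hypotheses.

### Results

Let $\Pi:Y\to M$ be the unit circle bundle of $K_M^{-1}=\Lambda^2_{\mathbb C}TM$. Let $R$ generate the circle action, and let $\alpha$ be the Levi-Civita connection form, so that $\alpha(R)=1$. The KE condition says that $d\alpha=\Pi^*\omega$.

A Lagrangian immersion $v:\Sigma\to M$ has a *Gauss lift* $u=e_1\wedge e_2:\Sigma\to Y$, where $e_1,e_2$ is an oriented orthonormal tangent frame. Up to sign, $u^*\alpha$ is the mean curvature form. We call $v$

- *balanced* if $u^*\alpha$ is exact;
- *taut* if $u^*\alpha=d(h\circ u)$ for some $h\in C^\infty(Y)$ with $Rh<1$.

Being balanced is necessary for being Hamiltonian isotopic to a minimal Lagrangian. Every balanced embedding is taut, because $h$ can be pulled back from $M$.

An embedded Lagrangian $L$ is *monotone* if $\omega+\pi\mu=0$ on $H_2(M,L)$, where $\mu$ is the Maslov class. This condition is purely symplectic, and it holds for every Lagrangian sphere. We show in §6 that a monotone Lagrangian becomes balanced after a symplectic isotopy of $M$.

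**Theorem A.** *Let $M$ be a closed negative KE surface. Let $v:\Sigma\to M$ be a monotone Lagrangian embedding or a taut Lagrangian immersion.*

1. *There are branched minimal Lagrangians $v_i:\Sigma_i\to M$, $1\le i\le k$, with $k\ge1$, such that*
$$\sum_i[v_i]=[v]\in H_2(M;\mathbb Z),\qquad \sum_i\operatorname{genus}\Sigma_i\le\operatorname{genus}\Sigma .$$
2. *Suppose that $\Sigma$ has positive genus and that no essential simple loop in $\Sigma$ becomes contractible in $M$. Then some branched minimal Lagrangian $\Sigma\to M$ induces the same map on $\pi_1$ as $v$, up to conjugacy.*

*Conversely, every branched minimal Lagrangian is homotopic to a branched cover of a taut immersion.*

Thus minimal Lagrangians and taut immersions generate the same subgroup of $H_2(M;\mathbb Z)$. Theorem A also holds for the $J$-minimal surfaces of [LP1], for every Kähler metric of negative Ricci curvature (§6).

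**Theorem B.** *Let $M$ be a closed negative KE surface of nonpositive sectional curvature. Let $L\subset M$ be an embedded, balanced, $\pi_1$-injective Lagrangian, and let $X\to M$ be the cover with $\pi_1X=\pi_1L$.*

*Then there is an exact Lagrangian regular homotopy from $L$ to an unbranched minimal Lagrangian immersion $m(L)$, and it lifts to an isotopy of embedded Legendrians in the contactization $X\times\mathbb R$. The immersed surface $m(L)$ depends only on the Hamiltonian isotopy class of $L$, and $m(L)=L$ if $L$ is minimal.*

**Theorem C.** *Let $S$ be a closed oriented surface of genus at least two. The Legendrian lift of any closed exact embedded Lagrangian $L\subset T^*S$ is Legendrian isotopic in $J^1S$ to the zero section.*

The nearby Lagrangian conjecture asks for a Hamiltonian isotopy. It is known for several low-genus surfaces, including the sphere, the torus and the Klein bottle [H, DGI, KB]. In higher genus, smooth isotopy was known [HI].

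I do not prove Hamiltonian isotopy in Theorem C. Nor do I prove that the surfaces in Theorem A are limits of mean curvature flow, or that every $M$ contains a taut immersion.

### Method

A taut immersion solves the minimal Lagrangian equation with $\alpha$ replaced by $\alpha-dh$. We deform $h$ to zero. Negativity of the Einstein constant makes the linearized equation invertible and bounds the area along the deformation. Solutions are pseudoholomorphic curves in a six-manifold, which gives compactness. A generic deformation meets no branch points of simple curves before its final time. In the setting of Theorem B, Legendrian contact homology excludes all singularities.

## 2. The equation

Sections 2–5 do not require the Einstein condition, except where stated. Call a 1-form $\lambda$ on $Y$ *admissible* if
$$d\lambda=\Pi^*\omega,\qquad \lambda(R)>0 .$$
Admissible forms make up a convex set.

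For $y\in Y$, choose a unitary basis with $e_1\wedge e_2=y$. Let $J_y$ be the conjugate-linear map with $e_1\mapsto e_2$ and $e_2\mapsto-e_1$. It commutes with $SU(2)$, so it depends only on $y$. It is an orthogonal complex structure inducing the same orientation as $I$, and
$$IJ_y=-J_yI,\qquad J_{e^{is}y}=e^{sI}J_y .$$
The $J_y$-complex lines are exactly the oriented Lagrangian planes with Gauss lift $y$.

For a map $u:\Sigma\to Y$ we always write $v=\Pi\circ u$. In a conformal coordinate $x_1+ix_2$, the subscripts $1,2$ denote partial derivatives.

**Definition.** A *$\lambda$-curve* is a nonconstant smooth map $u$ from a closed Riemann surface $(\Sigma,j)$ to $Y$ such that
$$u^*\lambda=0,\qquad dv\circ j=J_u\circ dv .$$
Its area is $A(u)=\int dA$, where $dA=|v_1|^2dx_1\wedge dx_2$.

Such curves in contact five-manifolds were studied by Bellettini [Be]. Since $d\Pi:\ker\lambda\to TM$ is an isomorphism, $u$ and $v$ have the same critical points. Immersed $\lambda$-curves are exactly the Gauss lifts of Lagrangian immersions that satisfy $u^*\lambda=0$.

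Suppose that $M$ is negative KE. Then taut immersions correspond to immersed $\lambda$-curves for admissible forms $\lambda=\alpha-dh$.

Also, $\alpha$-curves correspond to branched minimal Lagrangians. Indeed, along an $\alpha$-curve $J_u$ is parallel, so
$$\nabla_1v_1+\nabla_2v_2=J_u(\nabla_2v_1-\nabla_1v_2)=0 .$$
Conversely, the Gauss lift of a branched minimal Lagrangian is a parallel section of the flat bundle $v^*K_M^{-1}$ away from the branch points. It therefore extends smoothly across them.

We need three standard formulas (compare [LP1]). Let $v$ vary through Lagrangian immersions with velocity $V$, and let $H$ be the mean curvature. Cartan's formula gives
$$\partial_t(u^*\lambda)=d(\lambda(\dot u))+\omega(V,dv\,\cdot).\tag{1}$$
In any direction, the connection form of $e_1\wedge e_2$ is $\sum_i g(\nabla e_i,Ie_i)$. Hence
$$|u^*\alpha|=|H|,\qquad\text{and}\qquad \alpha(\dot u)=\Delta f\ \text{ if }V=I\nabla f,\tag{2}$$
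where $\Delta=\operatorname{div}\nabla$.

Let $e^{\rm hor}$ denote the lift of a vector $e$ to $\ker\alpha$. For $V=I\nabla f$ we have $\omega(V,dv\,\cdot)=-df$, and
$$\lambda(\dot u)-f=Pf:=\lambda(R)\,\Delta f+\lambda\big((I\nabla f)^{\rm hor}\big)-f .\tag{3}$$
The maximum principle gives
$$\|f\|_\infty\le\|Pf\|_\infty .\tag{4}$$
The operator $P:C^{2,1/2}\to C^{0,1/2}$ has index zero, so it is invertible.

## 3. Persistence and the area bound

The first lemma adapts the argument of [LP1].

**Lemma 1.** *Let $u$ be an immersed $\lambda$-curve. Let $\lambda_s=\lambda-dk_s$ depend smoothly on a finite-dimensional parameter $s$, with $k_0=0$. For small $s$ there is an immersed $\lambda_s$-curve near $u$. It depends smoothly on $s$ and is locally unique up to reparametrization.*

*Proof.* Choose an immersed Weinstein neighbourhood of $v$ whose fibres are normal to $v$. Nearby Lagrangian immersions are, up to reparametrization, the graphs $v_\sigma$ of small closed 1-forms $\sigma$. Integrating (1) gives
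$$u_\sigma^*\lambda=dQ(\sigma)-\sigma,\qquad Q(\sigma)=\int_0^1\lambda(\partial_ru_{r\sigma})\,dr .$$
Here $Q(\sigma)$ is a smooth pointwise function of the 1-jet of $\sigma$.

Thus $u_\sigma^*\lambda_s=0$ if and only if $\sigma=df$ for a function $f$ with
$$Q(df)-f-k_s\circ u_{df}=0 .$$
The derivative of this equation in $f$ at $(f,s)=(0,0)$ is $P$. The implicit function theorem and elliptic regularity finish the proof. ∎

**Lemma 2.** *Let $\lambda_t$, $0\le t\le1$, be a smooth path of admissible forms with $\dot\lambda_t=-dk_t$. There is a constant $C$, depending only on $M$ and the path, such that every smooth family $u_t$ of immersed $\lambda_t$-curves satisfies*
$$\Big|\frac{d}{dt}A(u_t)\Big|\le C\,A(u_t).$$

*Proof.* Parametrize the family so that $V=\dot v$ is normal, and put $f=\lambda_t(\dot u)-k_t\circ u$. Differentiating $u_t^*\lambda_t=0$ with (1) gives $V=I\nabla f$. By (3), $Pf=k_t\circ u$.

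By (4), $|f|\le C$. The equation then gives $|\Delta f|\le C(1+|\nabla f|)$. Therefore
$$\int|\nabla f|^2dA=-\int f\Delta f\,dA\le C\int(1+|\nabla f|)\,dA,$$
and so $\int|\nabla f|^2dA\le CA$.

For a unit tangent vector $e$, the condition $u^*\lambda_t=0$ reads
$$(u^*\alpha)(e)=-\lambda_t(e^{\rm hor})/\lambda_t(R).$$
By (2), $|H|\le C$. The first variation formula now gives $|\dot A|\le\int|H||\nabla f|\,dA\le CA$. ∎

The constant $C$ does not depend on the curvature or the topology of the surface. The estimate can therefore be carried through degenerations.

## 4. Compactness

Let $Z=(-1,1)\times Y$, with first coordinate $a$. Identify $TZ$ with $\mathbb C\oplus\Pi^*TM$ by $(da+i\lambda,d\Pi)$, and define
$$\mathbf J_\lambda=i\oplus J_{a,y},\qquad J_{a,y}=\cos a\,J_y+\sin a\,I .$$
This is a variant of the Eells–Salamon twistor structure [ES]. A map $U=(a,u):\Sigma\to Z$ is $\mathbf J_\lambda$-holomorphic exactly when
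$$\mathcal E:=dv\circ j-J_{a,u}\,dv=0,\qquad \mathcal G:=u^*\lambda-*da=0 .\tag{5}$$
The next lemma is modelled on Wolfson's theorem that totally real minimal surfaces in negative KE surfaces are Lagrangian [W].

**Lemma 3.** *The nonconstant closed $\mathbf J_\lambda$-holomorphic curves are exactly the maps $(0,u)$ with $u$ a $\lambda$-curve. They satisfy $c_1(U^*TZ)=0$.*

*Proof.* By (5),
$$d*da=v^*\omega=\sin a\,|v_1|^2dx_1\wedge dx_2 .$$
Multiply by $a$ and integrate. This shows that $a$ is constant and that either $a=0$ or $v$ is constant. In the latter case $u^*\lambda=0$ forces $u$ to be constant too.

For the last claim, $\omega-i\omega(J_y\cdot,\cdot)$ is a nowhere vanishing complex volume form on $(\Pi^*TM,J_y)$. ∎

All these curves lie in the compact set $\{0\}\times Y$. Their area for the Hermitian metric $da^2+\lambda^2+\Pi^*g$ is $A(u)$. So we may use the following standard results on pseudoholomorphic curves, none of which needs a taming form.

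**(F1)** [MS, §2.5 and Appendix E] Every curve is a holomorphic branched cover of a *simple* curve. A simple curve is an embedding away from finitely many points.

**(F2)** [MW; MS, Appendix E] Near any point of the image there is a $C^1$ chart of $Z$, with complex linear differential at that point, in which all branches of the curve are holomorphic polynomials. Here one uses suitable oriented $C^1$ coordinates on the domain.

**(F3)** [Gr, IS] For $\lambda$ in a compact family, areas of $\lambda$-curves have a positive lower bound. If $\lambda_n\to\lambda$, then any sequence of $\lambda_n$-curves of fixed genus and bounded area has a subsequence converging to a stable nodal curve.

In (F3), the nodal domain is obtained by collapsing disjoint circles. After reparametrization, convergence is uniform, and it is smooth away from these circles. Area and homology class pass to the limit.

## 5. Removing branch points

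Lemma 1 does not apply at branch points. We now show that they can be avoided, although we only allow the perturbations $\lambda\mapsto\lambda-dk$.

Linearize (5) at a $\lambda$-curve. Use the variables
$$b=\dot a,\qquad \phi=\lambda(\dot u),\qquad V=\dot v,$$
together with a variation $\dot j$ of the complex structure and $\dot\lambda=-dk$. Then
$$\dot{\mathcal E}=\nabla V\circ j-J_u\nabla V-\alpha(\dot u)\,I\,dv\circ j-b\,I\,dv+dv\circ\dot j,$$
$$\dot{\mathcal G}=d\phi+\omega(V,dv\,\cdot)-*db-d(k\circ u).$$
Here $\alpha(\dot u)=(\phi-\lambda(V^{\rm hor}))/\lambda(R)$.

Both $\dot{\mathcal E}$ and $I\,dv$ are $(j,J_u)$-antilinear forms. For two such forms put
$$\langle\eta,\eta'\rangle=g\big(\eta(\partial_1),\eta'(\partial_1)\big)\,dx_1\wedge dx_2 .$$
We have $g(Iv_1,\mathcal E(\partial_1))=\omega(v_1,v_2)-\sin a\,|v_1|^2$. Differentiating this with $j$ fixed gives
$$\langle I\,dv,\dot{\mathcal E}\rangle=d\big(\omega(V,dv\,\cdot)\big)-b\,dA .\tag{6}$$

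**Lemma 4.** *Let $u$ be a simple $\lambda$-curve with $du(p)=0$. Then the map*
$$(b,\phi,V,\dot j,k)\longmapsto\big(\dot{\mathcal E},\dot{\mathcal G},\nabla_1V(p)\big)$$
*is onto $H^2\oplus H^2\oplus T_{v(p)}M$. Here $(b,\phi,V)$ has Sobolev class $H^3$, and $\dot j$ and $k$ are smooth.*

*Proof.* The operator is elliptic in $(b,\phi,V)$, so the image is closed and of finite codimension. Suppose that distributions $\eta,\zeta$ and a vector $c$ satisfy
$$\int\langle\eta,\dot{\mathcal E}\rangle+\int\zeta\wedge\dot{\mathcal G}+g(c,\nabla_1V(p))=0\tag{7}$$
for all variations. We must show that they vanish.

The pair $(\eta,\zeta)$ solves a first-order elliptic system whose right-hand side is a combination of $\delta_p$ and its first derivatives. So it is smooth away from $p$ and lies in $H^{-3/2}$. We shall use that an $H^{-3/2}$ distribution supported at $p$ is a multiple of $\delta_p$.

Varying $\phi$ and $b$ in (7) gives, on all of $\Sigma$,
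$$d\zeta=\lambda(R)^{-1}\langle\eta,I\,dv\circ j\rangle,\qquad d*\zeta=\langle\eta,I\,dv\rangle .\tag{8}$$

Let $\Sigma^\circ$ be the complement of the finitely many critical or non-injective points of $u$. Every function in $C_c^\infty(\Sigma^\circ)$ has the form $k\circ u$. Varying $k$ therefore gives $d\zeta=0$ on $\Sigma^\circ$. By (8), $\eta(\partial_1)\perp Iv_2$ there. Varying $\dot j$ gives $\eta(\partial_1)\perp v_1,v_2$. Hence
$$\eta=\psi\,I\,dv\quad\text{on }\Sigma^\circ$$
for a smooth function $\psi$.

Now vary $V$ with support in $\Sigma^\circ$. Then $\sigma=\omega(V,dv\,\cdot)$ is an arbitrary compactly supported 1-form. By (6) and (7), $\int(\psi\,d\sigma+\zeta\wedge\sigma)=0$. So $\zeta=d\psi$ on $\Sigma^\circ$.

By (8), $d\zeta$ lies in $H^{-3/2}$, and it is supported at $p$. It is thus a multiple of $\delta_p$. Its integral is zero, so $d\zeta=0$ on $\Sigma$. Using local primitives of $\zeta$, we extend $\psi$ to an element of $H^{-1/2}(\Sigma)$ that is smooth away from $p$ and satisfies $d\psi=\zeta$. It follows that
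$$\eta=\psi\,I\,dv+\eta_0\delta_p$$
for some antilinear form $\eta_0$ at $p$.

Since $dv(p)=0$, the second equation in (8) becomes
$$d*d\psi=\psi\,dA\quad\text{on all of }\Sigma .$$
Hence $\psi$ is smooth, and integration by parts gives $\psi=0$. Now (7) says that
$$g\big(\eta_0(\partial_1),(\nabla_2V-J_u\nabla_1V)(p)\big)+g(c,\nabla_1V(p))=0$$
for every $V$. Therefore $\eta_0=0$ and $c=0$. ∎

**Lemma 5.**

(a) *Every simple $\lambda$-curve is homotopic to an immersed $(\lambda-dk)$-curve, for some arbitrarily small $k$.*

(b) *Let $\lambda_0,\lambda_1$ be admissible, with exact difference. They are joined by a path as in Lemma 2 such that every simple $\lambda_t$-curve with $0<t<1$ is immersed.*

*Proof.* (a) Choose finite-dimensional families of complex structures and of functions $k$, large enough that the map in Lemma 4 is onto at each critical point. The nearby solutions of (5) then form a finite-dimensional manifold $\mathcal U$.

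Near each critical point, the map $(U',q)\mapsto v'_1(q)$ on $\mathcal U\times\Sigma$ is transverse to the zero section. Its zero set has dimension $\dim\mathcal U+2-4$. So almost every nearby $U'\in\mathcal U$ is immersed.

(b) Let $\mathcal K$ be a separable Banach space, continuously and densely included in $C^\infty([0,1]\times Y)$. A Floer $C_\varepsilon$-space will do. For small $k\in\mathcal K$, put
$$\lambda_t=(1-t)\lambda_0+t\lambda_1-t(1-t)\,dk_t .$$

Fix a pointed surface $(\Sigma,p)$ of genus $\gamma$. The group $\operatorname{Aut}(\Sigma,j,p)$ has dimension $m=4$ if $\gamma=0$, and $m=0$ otherwise. All pointed complex structures are represented in countably many Teichmüller slices $\mathcal T$, each of dimension $6\gamma-4+m$.

Lemma 4 remains true with $\dot j$ tangent to $\mathcal T$. Indeed, the remaining variations of $j$ come from reparametrizations fixing $p$, and these lie in the kernel of the map in that lemma.

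Consequently, the tuples $(k,t,j,U)$ with $0<t<1$, $j\in\mathcal T$, $U$ a simple solution of (5) and $v_1(p)=0$ form a separable Banach manifold. By Riemann–Roch and Lemma 3, its projection to $\mathcal K$ is Fredholm of index
$$(6-6\gamma)+(6\gamma-4+m)+1-4=m-1 .$$

By the Sard–Smale theorem, we can choose $k$ to be a regular value for all $\gamma$ and all $\mathcal T$. A nonempty fibre over $k$ would have dimension $m-1$. It would also contain an $m$-dimensional orbit of $\operatorname{Aut}(\Sigma,j,p)$. So all these fibres are empty. ∎

## 6. Proof of Theorem A

**Proposition 6.** *Let $\lambda_0,\lambda_1$ be admissible, with exact difference, and let $u:\Sigma\to Y$ be a $\lambda_0$-curve. Then there is a nonempty finite family of $\lambda_1$-curves with total homology class $[u]$ and total genus at most that of $\Sigma$.*

*If $v$ satisfies the hypothesis of Theorem A(2), then there is a $\lambda_1$-curve $\Sigma\to Y$ whose projection induces $v_*$ on $\pi_1$, up to conjugacy.*

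*Proof.* Call a curve *good* if it is a branched cover $u'\circ\varphi$ of an immersed curve $u'$. Any deformation of $u'$ gives a deformation of $u'\circ\varphi$: keep $\varphi$ as a topological branched covering, and pull back the new complex structure. By (F1) and Lemma 5(a), after slightly changing $\lambda_0$ we may therefore assume that $u$ is good.

Choose $\lambda_t$ as in Lemma 5(b). Every $\lambda_t$-curve with $0<t<1$ is then good. By Lemmas 1 and 2, a good $\lambda_t$-curve is homotopic to a $\lambda_{t'}$-curve for all $t'>t$ close to $t$. Its area grows by a factor of at most $e^{C(t'-t)}$.

Let $\mathcal S$ be the set of $t\in[0,1]$ for which there is a nonempty finite family of $\lambda_t$-curves with

- total class $[u]$,
- total genus at most that of $\Sigma$, and
- total area at most $e^{Ct}A(u)$.

The set $\mathcal S$ is closed. Indeed, by (F3) the number of curves in such a family is bounded, and we can pass to nodal limits. Each limit has a nonconstant component, and the genera of its components sum to at most the original genus. We discard the constant components.

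By the deformation property above, $\mathcal S$ contains a neighbourhood of $0$, and it has no maximum in $(0,1)$. Hence $1\in\mathcal S$.

For the second assertion, define $\mathcal S$ using single curves $\Sigma\to Y$ with the prescribed map $\pi_1\Sigma\to\pi_1M$ and the same area bound. Only closedness needs a new argument.

Every collapsed circle is contractible in $M$, so by hypothesis it bounds a disc in $\Sigma$. The limit therefore consists of one component of full genus, with trees of spheres attached. After identifying this component with $\Sigma$, it induces the prescribed map on $\pi_1$. In particular it is nonconstant. ∎

*Proof of Theorem A.* First let $L$ be monotone. For a relative 2-cycle $D$, Stokes' theorem gives
$$\int_{\partial D}u^*\alpha=\omega(D)+\pi\mu(D)=0 .$$
So $[u^*\alpha]$ is the restriction of a class in $H^1(M;\mathbb R)$. By (1), a symplectic isotopy of $M$ with the opposite flux makes $L$ balanced, and hence taut.

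If $v$ is taut, apply Proposition 6 with $\lambda_0=\alpha-dh$ and $\lambda_1=\alpha$. The converse statement follows from (F1) and Lemma 5(a). ∎

**The $J$-minimal case.** Let $g_0$ be any Kähler metric of negative Ricci curvature on $M$. Take $g=-\mathrm{Ric}(g_0)$, which is again Kähler. Identify the two unit circle bundles by rescaling.

The connection form $\alpha_0$ of $g_0$ is then admissible. By [LP1, §2], the immersed $\alpha_0$-curves are exactly the Gauss lifts of the $J$-minimal immersions for $g_0$. With $\alpha_0$ in place of $\alpha$, the proof above gives Theorem A for branched $J$-minimal surfaces.

**Example.** Let $M$ be a smooth complete intersection surface with ample canonical bundle. By Lefschetz theory, vanishing cycles generate $\{B\in H_2(M;\mathbb Z):\omega(B)=0\}$. By Moser's theorem they are represented by embedded Lagrangian spheres. So every class with $\omega(B)=0$ is a sum of branched minimal Lagrangian spheres. The same holds with $J$-minimal spheres, for every Kähler metric of negative Ricci curvature.

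## 7. Singular points force positive double points

Fix a point $y$ in the image of a simple $\lambda$-curve $u$, in $Y$ or in a covering space of $Y$. Let $D$ be a union of small disjoint closed discs centred at the points of $u^{-1}(y)$. Call $y$ *singular* if it has more than one preimage or has a critical preimage.

**Lemma 7.** *If the discs are small enough, the following hold.*

(a) *Distinct points of $D$ have the same image under $v$ only if both are centres.*

(b) *Suppose that $y$ is singular. Let $w$ be a Lagrangian immersion of $D$ that is sufficiently $C^1$-close to $v|_D$ and whose self-intersections are transverse double points. Then the algebraic number of double points of $w$ is positive.*

*Proof.* Take the chart $\Psi$ given by (F2), so that $W=\Psi\circ(0,u):D\to\mathbb C^3$ is holomorphic. Since $u$ is simple, we may assume that $W$ is injective and immersive away from the centres.

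Put $\Xi(p,q)=W(p)-W(q)$, and consider the complex linear form $\ell=(da+i\lambda)\circ d\Psi^{-1}_0$. The $C^1$ function $a\circ\Psi^{-1}$ vanishes on the image of $W$. Hence $\operatorname{Re}\ell(\Xi)=o(|\Xi|)$ as $p$ and $q$ approach centres. We claim that
$$\ell(\Xi)=o(|\Xi|).\tag{9}$$

If not, some limit $[e]\in\mathbb{CP}^2$ of the directions $[\Xi]$ has $\ell(e)\ne0$. The closure of the graph of $[\Xi]$ is an analytic set. By curve selection there is a holomorphic arc through a pair of centres along which
$$\Xi=s^r(ce+O(s)),\qquad r\ge1,\quad c\neq0 .$$
Let $s\to0$ along a ray on which $s^rc\,\ell(e)>0$. This contradicts $\operatorname{Re}\ell(\Xi)=o(|\Xi|)$, and so proves (9).

Let $G$ be $\Psi^{-1}$ followed by the projection to $M$, written in a holomorphic chart centred at $\Pi(y)$. Its differential $dG_0$ is $(i,J_y)$-linear and is injective on $\ker\ell$. For $0\le s\le1$, put
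$$v^s=\big((1-s)G+s\,dG_0\big)\circ W .$$
Then, uniformly in $s$,
$$v^s(p)-v^s(q)=dG_0\,\Xi(p,q)+o(|\Xi(p,q)|).$$

By (9), on small discs each $v^s$ identifies only the centres. Away from the centres it is an immersion whose tangent planes are close to $J_y$-complex lines, so it is totally real for $I$. Taking $s=0$ proves (a). If $y$ is singular, then $v^1$ parametrizes a singular reduced plane curve germ, holomorphic for the constant structure $J_y$.

Consider $C^1$ maps $w:D\to\mathbb R^4$ that are totally real immersions near $\partial D$ and have no double point involving $\partial D$. For small $\varepsilon>0$, let $N(w)$ be the degree over $0$ of the map
$$D\times D\to\mathbb R^4,\qquad (p,q)\mapsto w(p)-w(q)+\varepsilon Iw_1(p).$$
This map has no zeros on the boundary. So $N$ is well defined and locally constant in the $C^1$ topology.

If $w$ is a totally real immersion on all of $D$, there are no zeros near the diagonal. If moreover its double points are transverse, then $N(w)$ is twice their algebraic number.

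A generic small holomorphic perturbation of $v^1$ is an immersion with $\delta$ positive nodes, where $\delta\ge1$ is the delta invariant of the singular germ. Thus, for $w$ as in (b),
$$N(w)=N(v^0)=N(v^1)=2\delta>0 .\qquad∎$$

## 8. Proof of Theorem B

**Step 1: there are no spheres.** Harmonic spheres in $M$ are constant, by nonpositive curvature. Proposition 6 then shows that no admissible form $\alpha-dh$ has a curve of genus zero. In particular $L$ has positive genus. Since $M$ is aspherical, $L\subset X$ is a homotopy equivalence.

**Step 2: the Legendrian family.** It follows that the pull-back of $Y$ to $X$ has a section $\sigma$ whose restriction to $L$ is homotopic to the Gauss lift. Consider the covering
$$\widetilde Y=X\times\mathbb R\to Y,\qquad (x,\theta)\mapsto e^{i\theta}\sigma(x).$$
On $\widetilde Y$ we have $\alpha=d\theta+\beta$, where $\beta=\sigma^*\alpha$ is a primitive of $\omega$.

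Choose $h\in C^\infty(M)$ such that $dh|_L$ is the pull-back of $\alpha$ by the Gauss lift. Put
$$\lambda_t=\alpha-(1-t)\,dh=dz+\beta,\qquad z=\theta-(1-t)h .$$
Lemma 1 continues the Gauss lift of $L$ to immersed $\lambda_t$-curves $u_t$. We lift these continuously to maps $\tilde u_t$ into $\widetilde Y$.

In the coordinates $(x,z)$, the lifts are Legendrians $\Lambda_t$ in the fixed contact manifold $(X\times\mathbb R,dz+\beta)$. The function $\theta$ on $\Lambda_t$ is the Lagrangian angle of its projection, relative to $\sigma$.

Embeddedness of $\Lambda_t$ is an open condition. Suppose that the family exists and is embedded on $[0,T)$, where $T\le1$. It suffices to show that it extends to $T$ with the same properties.

**Step 3: an inequality for Reeb chords.** A Reeb chord $c$ is a pair of points of $\Lambda_t$ over the same point of $X$, with heights $z^+>z^-$. Its length is $z^+-z^-$. Since $h$ is a function on $M$,
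$$\theta^+-\theta^-=z^+-z^->0 .$$

The set of chords is compact. So the inequality $\theta^+>\theta^-$ between Lagrangian angles still holds for all chords of any sufficiently small Legendrian perturbation $\Lambda'$ of $\Lambda_t$. Choose $\Lambda'$ so that its projection has only transverse double points.

At a chord of $\Lambda'$, the lower tangent plane has an oriented orthonormal basis $e_1,e_2$ such that the upper plane is spanned by $e^{ia_1}e_1$ and $e^{ia_2}e_2$, with $a_1,a_2\in(0,\pi)$. The degree of the chord is its Conley–Zehnder index minus one:
$$|c|=\frac{a_1+a_2-(\theta^+-\theta^-)}{\pi}-1\in\mathbb Z .\tag{10}$$
Three facts follow.

- Every chord has $|c|\le0$.
- If $\theta^+-\theta^-<\pi$, then $|c|\in\{0,-1\}$.
- The sign of the double point is $(-1)^{|c|}$.

For the last fact, the displayed basis of the upper plane has orientation $(-1)^{|c|+1}$, while $(e_1,e_2,Ie_1,Ie_2)$ is negatively oriented.

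We now use Legendrian contact homology over $\mathbb Z/2$. The exact symplectic manifold $X$ covers a closed Kähler manifold, so it has finite geometry at infinity. By [EES, Theorem 1.1], the differential graded algebra generated by the chords is a Legendrian isotopy invariant up to stable tame isomorphism. Here it is $\mathbb Z$-graded by (10), and its differential strictly decreases length. By [Ch], the set of linearized homologies, taken over all graded augmentations, is then also an invariant.

The Legendrian $\Lambda_0$ has no chords. So the chords of $\Lambda'$ span an acyclic complex whose differential has degree $-1$ and decreases length. There are no chords of degree $1$, so this differential is injective in degree $0$.

Let $n_d(\varepsilon)$ be the number of chords of degree $d$ and length less than $\varepsilon$. We conclude that
$$n_0(\varepsilon)\le n_{-1}(\varepsilon)\qquad\text{for every }\varepsilon>0 .\tag{11}$$

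**Step 4: the limit is embedded.** Take $t_n\uparrow T$. The areas are bounded by Lemma 2, so (F3) applies. No essential circle collapses, by $\pi_1$-injectivity. No sphere bubbles off, by Step 1. After passing to a subsequence and reparametrizing, $u_{t_n}$ therefore converges smoothly to a $\lambda_T$-curve $u_*$.

For large $n$, some lift of $u_*$ is close to $\tilde u_{t_n}$. Each such lift is an isomorphism on $\pi_1$, so any two of them differ by a deck transformation of $\widetilde Y\to Y$. Deck transformations preserve chords, their lengths and their degrees. We may thus assume that $\tilde u_{t_n}\to\tilde u_*$.

The curve $\tilde u_*$ represents a generator of $H_2(\widetilde Y)\cong\mathbb Z$, so it is simple. Suppose that it has singular points $y_1,\dots,y_r$, with $r\ge1$. Choose disjoint unions of discs $D_1,\dots,D_r$ for them as in Lemma 7.

Apply Lemma 7(a) at every point of the image. By compactness there is $\varepsilon>0$ such that distinct points of $\tilde u_*(\Sigma)$ over the same point of $X$ differ in height by more than $2\varepsilon$.

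Choose perturbations $\Lambda_n'$ of $\Lambda_{t_n}$ as in Step 3, with size tending to zero. Consider chords of $\Lambda_n'$ of length less than $\varepsilon$. Their ends subconverge to pairs $(p,q)$ with $\tilde u_*(p)=\tilde u_*(q)$. If $p=q$, then this point is critical. So for large $n$ both ends lie in the same $D_i$.

Conversely, by Lemma 7(a), chords with both ends in $D_i$ converge to centres. Their lengths and angle differences therefore tend to zero.

Thus, for large $n$, the chords of length less than $\varepsilon$ are exactly the double points of the projections of the individual $D_i$. They have degree $0$ or $-1$. By Lemma 7(b),
$$n_0(\varepsilon)-n_{-1}(\varepsilon)>0,$$
which contradicts (11).

So $\tilde u_*$ is an embedding. By Lemma 1, the local family through $u_*$ agrees with ours and extends it through $T$. The family therefore exists on $[0,1]$. Its projection is an exact Lagrangian regular homotopy, and we set $m(L)=\Pi\circ u_1$.

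**Step 5: invariance.** Let $L^s$ be a Hamiltonian isotopy. By (1), each $L^s$ is balanced. Choose functions $h^s$ as in Step 2, depending smoothly on $s$. The choices for a given Lagrangian form an affine space, so we may prescribe them at both ends.

By Lemma 1, the continuations depend continuously on $s$. At $t=1$ they are immersed $\alpha$-curves, and these are isolated by Lemma 1. Hence $m(L^s)$ is independent of $s$ and of the choices made.

If $L$ is minimal, take $h=0$ to get $m(L)=L$. ∎

## 9. Proof of Theorem C

Give $S$ a hyperbolic metric, and let $M=S\times\overline S$. This is a negative KE surface of nonpositive curvature. Its diagonal $S_0$ is a minimal Lagrangian, and the corresponding cover is
$$X=(\mathbb H^2\times\overline{\mathbb H^2})/\pi_1S .$$

We first identify $(X,S_0)$ symplectically with $T^*S$ and its zero section. In the hyperboloid model, the diagonal action of $SO_0(2,1)$ has moment map $(p,q)\mapsto p-q$, up to normalization. If $x$ is the midpoint of $p$ and $q$, then $p-q\in x^\perp$. The moment map of $T^*\mathbb H^2$ identifies $T_x^*\mathbb H^2$ with $x^\perp$.

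So $(p,q)\mapsto(x,p-q)$ is an equivariant diffeomorphism onto $T^*\mathbb H^2$ that intertwines the moment maps. The two symplectic forms therefore agree whenever one argument is tangent to an orbit. The orbits off the diagonal are hypersurfaces, so the forms agree everywhere.

Choose the section $\sigma$ to extend the Gauss lift of $S_0$. Then $\beta$ vanishes on $S_0$, so it differs from the standard primitive on $T^*S$ by an exact form. This identifies $(X\times\mathbb R,dz+\beta)$ with $J^1S$.

By theorems of Abouzaid and Kragh [Ab, Kr], the projection $L\to S$ is a homotopy equivalence and $L$ has zero Maslov class. Rescaling the fibres changes the lift of $L$ by a Legendrian isotopy. We may therefore assume that $L$ lies in a neighbourhood of $S_0$ that embeds in $M$.

Since the Maslov class vanishes, the Gauss lift of $L$ is $e^{i\theta}\sigma$ for a real function $\theta$. Its pull-back of $\alpha$ is $d\theta+\beta|_L$, which is exact. So $L\subset M$ is balanced. Theorem B gives a Legendrian isotopy in $J^1S$ from the lift of $L$ to the lift of a minimal immersion $v:\Sigma\to X$.

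The function $\operatorname{dist}(p,q)^2$ descends to a smooth convex function on $X$. Off $S_0$, its Hessian has a one-dimensional kernel. Its pull-back by $v$ is therefore subharmonic, and strictly so at points mapped off $S_0$. Since $\Sigma$ is closed, $v(\Sigma)\subset S_0$.

Thus $v$ is a covering of $S_0$ that induces an isomorphism on $\pi_1$, so it is a diffeomorphism. Its Legendrian lift is a vertical translate of the zero section, and translating it back completes the isotopy. ∎
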